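\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}

\title[Failure of typical periodic optimization]{Failure of typical periodic optimization for smooth functions over an Anosov diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $C^{1+\alpha}$ Anosov diffeomorphism of the four-torus and a non-empty $C^r$-open set of functions, with $r$ a large integer, all of which have the same unique maximizing measure. This measure is not periodic. Hence the Yuan--Hunt conjecture, which holds for Lipschitz and $C^1$ functions over every Anosov diffeomorphism, does not extend to $C^r$ or $C^\infty$ functions. The measure is carried by a subshift embedded in such a way that every smooth function is cohomologous to a constant on it, with a $C^{1+\alpha}$ transfer function.
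\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a continuous self-map of a compact metric space $X$, and let $\mathcal M(T)$ be the set of its invariant Borel probability measures. For a continuous function $f:X\to\R$, \emph{ergodic optimization} studies the number
\[
\beta(f)=\max_{\mu\in\mathcal M(T)}\int f\dif\mu
\]
and the measures attaining it, which are called \emph{maximizing}. A measure is \emph{periodic} if it is carried by a periodic orbit. Surveys can be found in \cite{Boc18,Jen19}.

Following the experiments of Hunt and Ott \cite{HO96}, Yuan and Hunt \cite[Conjecture~1.1]{YH99} conjectured that over an Axiom~A or uniformly expanding system, a topologically generic smooth function has a periodic maximizing measure. As evidence, they showed that the optimality of a non-periodic orbit can always be destroyed by a $C^1$-small perturbation of the function. Contreras \cite{Con16} proved the conjecture for Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ19} proved it for H\"older, Lipschitz and $C^1$ functions over a class of systems containing all Anosov diffeomorphisms, and left higher regularity open. A measure-theoretic version for Lipschitz functions on subshifts of finite type is due to Hao, Koval and Li \cite{HKL26}.

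In the $C^r$ topology with $r\ge2$, Gao, Shen and Zhang \cite{GSZ25} proved the conjecture for real analytic expanding circle maps and for generic $C^r$ ones. In the opposite direction, Huang, Jenkinson, Xu and Zhang \cite{HJXZ26} found a shift space, with periodic measures dense among invariant ones, on which periodic optimization is not typical among Lipschitz functions. That shift is not of finite type, and we know of no earlier counterexample among the systems considered by Yuan and Hunt.

We give such a counterexample. Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, acting on $\T^2$, and let $\lambda=(3+\sqrt5)/2$ be its larger eigenvalue.

\begin{maintheorem}
There exist $\alpha_0\in(0,1)$ and positive integers $m,r$ such that every $C^1$ neighborhood of the automorphism $A^m\times A$ of $\T^4$ contains a $C^{1+\alpha_0}$ Anosov diffeomorphism $T$ with the following property. There are a non-atomic measure $\mu\in\mathcal M(T)$ and a function $f\in C^\infty(\T^4)$ such that $\mu$ is the unique maximizing measure of every function in some $C^r$ neighborhood of $f$.
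\end{maintheorem}

By \cite{HLMXZ19}, periodic optimization is open and dense in $C^1(\T^4)$ for this same $T$. So the answer to the question of Yuan and Hunt depends on the regularity of the functions. Our $\alpha_0$ is very small and our $r$ is very large. The theorem does not decide the conjecture for diffeomorphisms of class $C^2$ or smoother, for small values of $r$ such as $r=2$, or for expanding maps.

The main ingredient is a result on the cohomological equation. Let $\sigma$ be the shift on $\{0,1\}^\Z$. Given $m$, put $\kappa=\lambda^{-m}$ and
\[
s(x)=\sum_{n\ge1}x_{-n}\kappa^n,\qquad v(x)=\sum_{n\ge0}x_n\kappa^n .
\]
These are the stable and unstable coordinates of an affine horseshoe. We add a third coordinate $u$, which will be weakly unstable. We use the maximum norm on $\R^n$, and $\|\varphi\|_r$ denotes the supremum of the partial derivatives of $\varphi$ of order at most $r$.

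\begin{thm}[Smooth functions are coboundaries]\label{thm:cob}
There exist integers $m\ge100$ and $r\ge2$, constants $\alpha\in(0,1)$ and $C>0$, a non-empty subshift $S\subset\{0,1\}^\Z$ without periodic points, and a continuous function $u:S\to\R$ with the following properties. Write $\iota=(s,v,u):S\to\R^3$ and $\delta(x,y)=|\iota(x)-\iota(y)|$.
\begin{enumerate}
\item[(i)] The function $g=u\circ\sigma-\lambda u$ satisfies $|g(y)-g(x)|\le C\delta(x,y)^{1+\alpha}$.
\item[(ii)] For every $\varphi\in C^r(\R^3)$ with $\|\varphi\|_r\le1$ there are $\bar\varphi\in\R$ and $w:S\to[-C,C]$ such that $\varphi\circ\iota=\bar\varphi+w\circ\sigma-w$ and
\begin{equation}\label{eq:whit}
\big|w(y)-w(x)-\xi(x)\cdot(\iota(y)-\iota(x))\big|\le C\delta(x,y)^{1+\alpha}.
\end{equation}
Here $\xi=(\xi_s,\xi_v,\xi_u)$ is given by
\begin{gather*}
\xi_s(x)=-\sum_{j\ge0}\kappa^j\,\partial_s\varphi(\iota\sigma^jx),\qquad
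\xi_v(x)=\sum_{j\ge1}\kappa^j\,\partial_v\varphi(\iota\sigma^{-j}x),\\
\xi_u(x)=\sum_{j\ge1}\lambda^{-j}\,\partial_u\varphi(\iota\sigma^{-j}x).
\end{gather*}
\item[(iii)] $\sum_{j\in\Z}\lambda^{-|j|}\delta(\sigma^jx,\sigma^jy)\le C\delta(x,y)^\alpha$.
\end{enumerate}
\end{thm}

The Main Theorem follows quickly. By (i), the shift on $\iota(S)$ extends to a $C^{1+\alpha}$ Anosov diffeomorphism. By (ii), a smooth function can reward an orbit at distance $d$ from $\iota(S)$ by at most $O(d^{1+\alpha})$, up to a coboundary. We then alter the diffeomorphism off $\iota(S)$ so that the coordinate function $u$ penalizes such an orbit by about $d^{1+\alpha/2}$.

The sequences in $S$ are made of nested blocks, and $u$ is a sum of terms $V_k-H_k+e_k$ of rapidly decreasing size. The main term $V_k$ records some bits that lie far in the future, so that the point $\iota(x)$ reveals the position of $x$ in its block of the next level. This term changes the Birkhoff sums of smooth functions, and the other two undo the change. The term $H_k$ cancels the first order effect a short time after it occurs. It depends on the recent past, that is, on the stable coordinate, and it is the reason why $T$ is only $C^{1+\alpha_0}$. The term $e_k$ cancels the higher order effects by polynomial interpolation, and it is the reason why $r$ is large.

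Two ideas come from the study of lattice models. Mi\c{e}kisz \cite{Mie99} related the stability of a non-periodic ground state to bounded fluctuations in the counts of local patterns; see also \cite{GM24}. Canright and Watson \cite{CW96} used the fact that a word and its mirror image have the same pair correlations to produce degenerate ground states.

The Main Theorem also rules out the measure-theoretic forms of the conjecture for our $T$. Prevalence is meant in the sense of \cite{HSY92}.

\begin{cor}\label{cor:prev}
Let $T$ and $r$ be as in the Main Theorem.
\begin{enumerate}
\item For each $n\in\{r,r+1,\dots,\infty\}$, the functions having a periodic maximizing measure are neither dense nor prevalent in $C^n(\T^4)$.
\item For every large $n$, the space of real trigonometric polynomials of degree at most $n$ contains a non-empty open set of functions with no periodic maximizing measure.
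\end{enumerate}
\end{cor}

Theorem~\ref{thm:cob} is proved in \S\ref{sec:cob}, the Main Theorem in \S\ref{sec:main}, and Corollary~\ref{cor:prev} in \S\ref{sec:cor}.

\section{A cohomological result}\label{sec:cob}

We define $S$ in \S\ref{ss:shift} and $u$ in \S\ref{ss:u}. In \S\ref{ss:proof} we deduce Theorem~\ref{thm:cob} from a statement about sums over blocks, which is then proved in \S\ref{ss:interp}. Intervals of positions are intervals of integers.

\subsection{The subshift}\label{ss:shift}
Let $R\ge20$ be an integer, and put $L=8R+4$ and $N_k=L^k$. Let $\mathsf p,\mathsf q$ be binary words of length $2R$, both ending in $0011$, and let $\bar{\mathsf p},\bar{\mathsf q}$ be their reversals. For $b,b'\in\{0,1\}$ consider the word of length $L$
\[
\mathsf w(b,b')=\mathsf p\;b\;(1-b)\;\bar{\mathsf p}\;\;\mathsf q\;b'\;(1-b')\;\bar{\mathsf q},
\]
with letters numbered from $0$ to $L-1$. Each half of this word contains one \emph{free pair}. It occupies the places $c,c+1$, where $c=c_0:=2R$ in the first half and $c=c_1:=6R+2$ in the second. Changing the bit of a half replaces that half by its mirror image.

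For $a\in\{0,1\}^\Z$, let $\Theta(a)$ be the sequence which reads $\mathsf w(a_{n+R},a_n)$ on $[nL,(n+1)L)$ for every $n$. The map $\Theta$ is continuous and injective, and $\Theta\circ\sigma=\sigma^L\circ\Theta$.

\begin{lem}\label{lem:rec}
If $R$ is large, then $\mathsf p,\mathsf q$ can be chosen so that any $R$ consecutive symbols of any $\Theta(a)$ determine their position modulo $L$.
\end{lem}

\begin{proof}
Choose the unprescribed letters of $\mathsf p,\mathsf q$ independently and uniformly. Fix $i\not\equiv i'\pmod L$ and consider the equations $\Theta(a)_{i+j}=\Theta(a')_{i'+j}$, $0\le j<R$. At most $20$ of them involve a free pair or a prescribed letter. At most one has the same random letter on both sides, since this requires $i+i'+2j\equiv4R+1\pmod L$. The others do not depend on $a,a'$, and each random letter occurs in at most four of them. So we can select at least $(R-21)/7$ equations with no letter in common. They all hold with probability at most $2^{-(R-21)/7}$. There are fewer than $L^2$ pairs of residues $i,i'$, and $L^22^{-(R-21)/7}<1$ for large $R$.
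\end{proof}

Fix such $R,\mathsf p,\mathsf q$, and let
\[
S=\bigcap_{k\ge0}\ \bigcup_{0\le i<N_k}\sigma^i\Theta^k\big(\{0,1\}^\Z\big).
\]
This is a decreasing intersection of non-empty subshifts, and $\Theta(S)\subset S$. By Lemma~\ref{lem:rec} and induction, each $x\in S$ has for each $k\ge0$ a unique representation
\[
x=\sigma^{i_k(x)}\Theta^k(a^k(x)),\qquad 0\le i_k(x)<N_k .
\]
We call $i_k(x)$ the \emph{offset}. It satisfies $i_k(\sigma x)\equiv i_k(x)+1\pmod{N_k}$, so $S$ has no periodic point. The \emph{blocks of level $k$} of $x$ are the intervals $[nN_k,(n+1)N_k)-i_k(x)$. For $k\ge1$ each block is split into two equal \emph{half-blocks}, and the \emph{type} of $x$ is
\[
\tau_k(x)=(i_k(x),b_k(x)),\qquad
b_k(x)=\begin{cases}a^k_R(x)&\text{if }i_k(x)<N_k/2,\\ a^k_0(x)&\text{otherwise.}\end{cases}
\]
The offset and type of a position $p$ are those of $\sigma^px$. All positions of a half-block have the same $b_k$, which we call the bit of the half-block.

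Put $o_0=0$, $o_0'=1$, and for $k\ge1$ put $o_k=(c_0-2)N_{k-1}$ and $o_k'=(c_1-2)N_{k-1}$. The $n$th \emph{wire of level $k$} of $x$ is the interval
\[
[(n-R)N_k+o_k,\ nN_k+o_k')-i_k(x),
\]
and we say that it \emph{carries} the bit $a_n^k(x)$. For $k\ge1$ it joins the two half-blocks whose bit is $a^k_n(x)$. The indices of the wires containing $0$ form one of the intervals $[0,R-1]$, $[0,R]$, $[1,R]$. Let $\omega_k(x)$ consist of $i_k(x)$ and the bits carried by these wires. In particular $\omega_0(x)$ amounts to $(x_0,\dots,x_R)$.

\begin{lem}\label{lem:local}
Let $k\ge1$ and $x\in S$.
\begin{enumerate}
\item[(a)] $\tau_k(x)$ determines $\omega_l(x)$ for $0\le l<k$, $\tau_l(x)$ for $1\le l<k$, and $x|_{[-N_{k-1},N_{k-1}]}$.
\item[(b)] If $i_k(x)\in\{0,N_k/2\}$, then $i_k(x)$ alone determines $x|_{[-N_{k-1},N_{k-1}]}$ and the bits $a^{k-1}_n(x)$, $-R\le n<2R$.
\item[(c)] $x|_{[-N_{k+2},N_{k+2}]}$ determines $\tau_k(x)$.
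\item[(d)] $\omega_{k-1}(x)$ determines $i_k(x)$, and also the bit of any wire of level $k$ with an endpoint in $[-N_{k-1},N_{k-1}]$. Consequently $\omega_{k-1}(x)$ and $\omega_k(x)$ together determine $\omega_k(\sigma x)$.
\item[(e)] Every block of level $k+1$ contains every type of level $k$ at least twice.
\end{enumerate}
\end{lem}

\begin{proof}
We have $a^{k-1}(x)=\sigma^j\Theta(a^k(x))$ with $j=\lfloor i_k(x)/N_{k-1}\rfloor$. The only free pair that can meet $[j-R,j+2R]$ is the one in the same half as $j$. So $\tau_k(x)$ determines $i_{k-1}(x)$ and $a^{k-1}_n(x)$ for $-R\le n\le2R$. If $j\in\{0,L/2\}$, then no free pair meets $[j-R,j+2R)$. The offset $i_{k-1}(x)$ and the bits with $-R\le n<2R$ determine $\omega_{k-1}(x)$ and, when $k\ge2$, the types $\tau_{k-1}(\sigma^px)$ for $|p|\le N_{k-1}$. Now (a) and (b) follow by induction.

If $M\ge R$, then $x|_{[-M,M]}$ determines $i_1(x)$ by Lemma~\ref{lem:rec}, and hence $a^1_n(x)$ for $|n|\le M/L-1$. Iterating gives (c).

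The state $\omega_{k-1}(x)$ includes $R$ consecutive bits of $a^{k-1}(x)$. So it determines $j$, and with it $i_k(x)$. If a wire of level $k$ has an endpoint in $[-N_{k-1},N_{k-1}]$, then its bit is the first letter of a free pair and equals $a_n^{k-1}(x)$ for some $1\le n\le4$, where $n$ is determined by $j$. This proves (d). Finally, (e) holds because $\mathsf p$ ends in $0011$.
\end{proof}

\begin{lem}\label{lem:interval}
Let $k\ge1$, and fix one half of $[0,N_k)$. The offsets $i$ in this half for which the types $(i,0)$ and $(i,1)$ give different values of $(\omega_0,\dots,\omega_{k-1})$ form an interval. It contains $o_k$ in the case of the first half, and $o_k'$ in the case of the second.
\end{lem}

\begin{proof}
Number the blocks and wires of level $k-1$ from the start of the block of level $k$. Changing the bit of the half-block changes the bits of level $k-1$ numbered $c$ and $c+1$, where $c\in\{c_0,c_1\}$. So $\omega_{k-1}$ changes exactly on the union $J$ of the wires $c$ and $c+1$. This is an interval containing $(c-2)N_{k-1}$, which settles the case $k=1$.

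For $k\ge2$, the states $\omega_0,\dots,\omega_{k-2}$ are functions of $\tau_{k-1}$. This type changes only on the first halves of the blocks $c-R$, $c-R+1$ and on the second halves of the blocks $c$, $c+1$. By induction, in each of these four half-blocks the states change on an interval containing the position of offset $o_{k-1}$ or $o'_{k-1}$. That position lies in $J$ or is adjacent to it. So the union of $J$ and the four intervals is an interval.
\end{proof}

\subsection{The weakly unstable coordinate}\label{ss:u}
Fix an integer $h$ with $\sum_{j=3}^h1/j\ge240L^2$, and set
\[
m=3L^{2h+10},\quad \gamma=L^{-h-7},\quad \alpha=L^{-2h-13},\quad
\eps_k=\lambda^{-N_{k+h+8}},\quad D_k=N_{k-h-4}.
\]
These choices give $\eps_{k+1}=\eps_k^L$ and
\begin{equation}\label{eq:scales}
\begin{gathered}
\kappa^{N_{k-h-1}}=\eps_k^{3L},\qquad \kappa^{D_k}=\eps_k^{3/L^2},\qquad \eps_{k-h-7}=\eps_k^\gamma,\\
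\lambda^{-N_k}=\eps_k^{\gamma/L},\qquad \lambda^{-D_k}=\eps_k^{L\alpha}.
\end{gathered}
\end{equation}
Note that $N_k=O(\log(1/\eps_k))$. Given $x,y\in S$ and a function $\psi$ on $S$, write $\Delta\psi=\psi(y)-\psi(x)$. The quantity $\max(|\Delta s|,|\Delta v|)$ is at most $\kappa^n$ if $x,y$ agree on $[-n,n]$, and at least $\kappa^n/2$ otherwise.

Let $k_0$ be a large integer and let $k\ge k_0$. If the $n$th wire of level $k$ contains $0$, give it the \emph{weight}
\[
\eps_k\lambda^{\,i_k(x)-(n+2)N_k}.
\]
The weights lie in $[\eps_k^{1+\gamma/4},\eps_k\lambda^{-N_k}]$, and those of consecutive wires have ratio $\lambda^{N_k}$. If a wire contains both $0$ and $1$, its weight is multiplied by $\lambda$ when $x$ is replaced by $\sigma x$. Let $V_k(x)$ be the sum of the weights of the wires of level $k$ that contain $0$ and carry the bit $1$.

Let $\theta_k(x)$ be the least integer $j\ge D_k$ with $\tau_{k-h-7}(\sigma^jx)=\tau_{k-h-7}(x)$. By Lemma~\ref{lem:local}(e), $\theta_k\le2D_k$. By Lemma~\ref{lem:local}(c), the numbers $\theta_k(\sigma^{-j}x)$, $0\le j\le2D_k$, are determined by $x|_{[-3D_k,3D_k]}$. Define
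\[
H_k(x)=\sum_{j:\ \theta_k(\sigma^{-j}x)=j}V_k(\sigma^{-j}x).
\]
Call a function $e_k:S\to\R$ \emph{admissible} if it depends only on $\omega_k(x)$ and $|e_k|\le\eps_k^{3/2}$. Given admissible functions $e_k$, $k\ge k_0$, put
\[
u_k=V_k-H_k+e_k,\qquad u=\sum_{k\ge k_0}u_k,\qquad u_{<k}=\sum_{k_0\le l<k}u_l,\qquad \iota_k=(s,v,u_{<k}).
\]
For large $k_0$ we have $|u_k|\le\eps_k/4$. Each $u_k$ is locally constant, so $u$ is continuous. Neither $k_0$ nor the constants in this subsection depend on the choice of the admissible functions.

\begin{lem}\label{lem:sep}
Let $k\ge k_0$. Suppose that $\omega_l(x)=\omega_l(y)$ for all $l<k$, and that $x,y$ agree on $[-3D_k,3D_k]$. Then $\Delta u_{<k}=0$ and
\begin{equation}\label{eq:V}
V_k(\sigma^{-j}y)-V_k(\sigma^{-j}x)=\lambda^{-j}\Delta V_k,\qquad -1\le j\le2D_k .
\end{equation}
Suppose also that $\omega_k(x)\ne\omega_k(y)$, and let $\rho$ be the largest weight of a wire of level $k$ through $0$ whose bits for $x$ and $y$ differ. Then
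\[
\rho/2\le|\Delta V_k|\le2\rho,\qquad \Delta u=\Delta V_k+O(\rho^{1+\alpha}),\qquad |\Delta u|\ge\rho/4\ge\eps_k^2 .
\]
The last two estimates also hold with $u_{<n}$ in place of $u$, for any $n>k$.
\end{lem}

\begin{proof}
Let $k_0\le l\le k$. By Lemma~\ref{lem:local}(d), $x$ and $y$ have the same wires of level $l$, and a wire on which their bits differ either contains $[-2D_l,1]$ or misses it. This gives \eqref{eq:V} at level $l$. The sums defining $H_l(x)$ and $H_l(y)$ run over the same indices $j\ge D_l$, so $\Delta H_l=O(\lambda^{-D_l}|\Delta V_l|)$. For $l<k$ we have $\Delta V_l=\Delta e_l=0$, and hence $\Delta u_l=0$.

At level $k$, the bounds on $\Delta V_k$ follow from the ratio of the weights. Since $\rho\ge\eps_k^{1+\gamma/4}$, both $\Delta H_k=O(\rho\,\eps_k^{L\alpha})$ and the remaining terms, which are $O(\eps_k^{3/2})$, are $O(\rho^{1+\alpha})$. The lower bound on $|\Delta u|$ follows if $k_0$ is large.
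\end{proof}

Combining this with Lemma~\ref{lem:local}(a), we see that for $k\ge k_0$,
\begin{equation}\label{eq:type}
\tau_k(x)=\tau_k(y)\quad\Longrightarrow\quad \Delta u_{<k}=0,\quad |\Delta\iota_k|\le\eps_k^{3L},\quad |\Delta\iota|\le\eps_k .
\end{equation}

Now let $x\ne y$ be points of $S$ with $\delta=\delta(x,y)$ small. They agree on $[-N_{k_0+2},N_{k_0+2}]$, so $\omega_l(x)=\omega_l(y)$ for $l<k_0$. Define their \emph{separation level} to be the least $k\ge k_0$ such that $\omega_k(x)\ne\omega_k(y)$ or $x,y$ differ somewhere in $[-4D_k,4D_k]$. Then $\omega_l(x)=\omega_l(y)$ for all $l<k$, and $\Delta u_{<k}=0$ by the proof of Lemma~\ref{lem:sep}. There are two cases.
\begin{itemize}
\item[(I)] The sequences differ in $[-4D_k,4D_k]$. Then $\delta\ge\kappa^{4D_k}/2\ge\eps_k^{1/4}$.
\item[(II)] They agree on $[-4D_k,4D_k]$. Then all of Lemma~\ref{lem:sep} applies, and $\rho/4\le\delta\le\kappa^{4D_k}$.
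\end{itemize}
In both cases $\delta\ge\eps_k^{1+\gamma/4}/4$. In particular $k\to\infty$ as $\delta\to0$, and
\begin{equation}\label{eq:absorb}
\eps_k^{1+\gamma/2}=O(\delta^{1+\alpha}),\qquad \eps_k=O(\delta^\alpha).
\end{equation}

The functions $e_k$ will be chosen so as to have the following property.

\begin{prop}\label{prop:balance}
There are an integer $r\ge2$ and admissible functions $e_k$ such that the following holds whenever $\|\varphi\|_r\le1$ and $k\ge k_0$. For any $x\in S$ and any half-block $J$ of level $k$ of $x$, the sum $\sum_{p\in J}\varphi(\iota_k\sigma^px)$ differs by $O(\eps_k^2)$ from a number that depends only on $\varphi$, on $k$, and on whether $J$ is a first or a second half.
\end{prop}

Here and below, implied constants do not depend on $k$, $\varphi$, or the points of $S$ involved.

\subsection{Proof of Theorem~\ref{thm:cob} assuming Proposition~\ref{prop:balance}}\label{ss:proof}
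The functions to be estimated are bounded, so it is enough to treat pairs $x\ne y$ with $\delta=\delta(x,y)$ small. The separation level of such a pair is then large.

\begin{proof}[Proof of (i)]
Let $k$ be the separation level. By Lemma~\ref{lem:local}(d), $\omega_l(\sigma x)=\omega_l(\sigma y)$ for $l<k$. Also $\sigma x$ and $\sigma y$ agree on $[-3D_l,3D_l]$ for $k_0\le l<k$. So $u_{<k}$ takes equal values at $\sigma x$ and $\sigma y$, as it does at $x$ and $y$. In case (I) this gives $\Delta g=O(\eps_k)=O(\delta^4)$. In case (II), Lemma~\ref{lem:sep} applies to both $(x,y)$ and $(\sigma x,\sigma y)$, with largest weights $\rho$ and $\lambda\rho$. By \eqref{eq:V} with $j=-1$ the main terms cancel, and $\Delta g=O(\rho^{1+\alpha})=O(\delta^{1+\alpha})$.
\end{proof}

\begin{proof}[Proof of (iii)]
For close pairs, $\sigma$ multiplies $\Delta s$ by $\kappa$ and $\Delta v$ by $\kappa^{-1}$, and it replaces $\Delta u$ by $\lambda\Delta u+O(\delta^{1+\alpha})$. So $\sigma$ and $\sigma^{-1}$ expand small distances by a factor at most $2/\kappa$. Since $\iota(S)$ is bounded, we get
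\begin{equation}\label{eq:growth}
\delta(\sigma^jx,\sigma^jy)=O\big(\min\{1,(2/\kappa)^{|j|}\delta\}\big).
\end{equation}
Now use $\min\{1,t\}\le t^\alpha$ and $(2/\kappa)^\alpha\le\lambda^{(m+1)\alpha}<\lambda$.
\end{proof}

\begin{proof}[Proof of (ii)]
\emph{Step 1: approximate solutions.} Let $k\ge k_0+h+7$. Put $\varphi_k=\varphi\circ\iota_k$ and $\psi=(\partial_u\varphi)\circ\iota$. By Proposition~\ref{prop:balance} there is a number $\bar\varphi_k$ such that the sum of $\varphi_k-\bar\varphi_k$ over any block of level $k$ is $O(\eps_k^2)$. Define
\[
P_k(x)=\sum_{j=1}^{i_k(x)}(\varphi_k-\bar\varphi_k)(\sigma^{-j}x),\qquad
F_k(x)=\sum_{j\ge1:\ \theta_k(\sigma^{-j}x)\ge j}(\psi V_k)(\sigma^{-j}x).
\]
Then $P_k\circ\sigma-P_k=\varphi_k-\bar\varphi_k+O(\eps_k^2)$. The sum defining $F_k$ has at most $2D_k$ terms, so $F_k=O(\eps_k)$. Moreover,
\[
F_k(\sigma x)-F_k(x)=(\psi V_k)(x)-\sum_{j:\ \theta_k(\sigma^{-j}x)=j}(\psi V_k)(\sigma^{-j}x).
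\]
In the last sum, $\sigma^{-j}x$ and $x$ have the same type of level $k-h-7$. So $\psi(\sigma^{-j}x)=\psi(x)+O(\eps_k^\gamma)$ by \eqref{eq:type} and \eqref{eq:scales}, and therefore
\[
F_k\circ\sigma-F_k=\psi\cdot(V_k-H_k)+O(\eps_k^{1+\gamma}).
\]
Taylor's formula gives $\varphi\circ\iota=\varphi_k+\psi\cdot(V_k-H_k)+O(\eps_k^{3/2})$. Hence $w_k=P_k+F_k$ satisfies
\begin{equation}\label{eq:approx}
w_k\circ\sigma-w_k=\varphi\circ\iota-\bar\varphi_k+O(\eps_k^{1+\gamma}).
\end{equation}

\emph{Step 2: convergence.} Let $\bar\varphi$ be the integral of $\varphi\circ\iota$ with respect to some invariant measure on $S$. Integrating \eqref{eq:approx} gives $\bar\varphi_k=\bar\varphi+O(\eps_k^{1+\gamma})$. So $w_{k+1}-w_k$ changes by $O(\eps_k^{1+\gamma})$ at each step along an orbit.

On the set $\{i_{k+1}=0\}$ we have $P_k=P_{k+1}=0$ and $F_{k+1}=O(\eps_{k+1})$. By Lemma~\ref{lem:local}(b), the values of $V_k$, $\tau_k$ and $\theta_k$ at $\sigma^{-j}x$, $j\le 2D_k$, are the same for all $x$ in this set. By \eqref{eq:type}, $F_k$ is then constant on it up to $O(\eps_k^2)$. Every orbit visits the set once in every $N_{k+1}$ steps, so $w_{k+1}-w_k$ is constant on $S$ up to $O(N_{k+1}\eps_k^{1+\gamma})=O(\eps_k^{1+\gamma/2})$.

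Fix $x_*\in S$. It follows that $w_k-w_k(x_*)$ converges uniformly to a function $w=O(1)$ with $w\circ\sigma-w=\varphi\circ\iota-\bar\varphi$, and that
\[
\Delta w=\Delta P_k+\Delta F_k+O(\eps_k^{1+\gamma/2}).
\]
From now on let $k$ be the separation level of $x,y$. In view of \eqref{eq:absorb}, the estimate \eqref{eq:whit} will follow from
\begin{align}
\Delta F_k&=\xi_u(x)\Delta u+O(\delta^{1+\alpha}),\label{eq:F}\\
\Delta P_k&=\xi_s(x)\Delta s+\xi_v(x)\Delta v+O(\delta^{1+\alpha}).\label{eq:P}
\end{align}

\emph{Step 3: proof of \eqref{eq:F}.} In case (I), both $\Delta F_k$ and $\Delta u$ are $O(\eps_k)=O(\delta^4)$. In case (II), the sums defining $F_k(x)$ and $F_k(y)$ run over the same set of indices, which contains $[1,D_k]$ and is contained in $[1,2D_k]$. For these indices, \eqref{eq:growth} gives
\[
\psi(\sigma^{-j}y)-\psi(\sigma^{-j}x)=O\big((2/\kappa)^{2D_k}\kappa^{4D_k}\big)=O(\kappa^{D_k})=O(\eps_k^\gamma).
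\]
Together with \eqref{eq:V}, this yields
\[
\Delta F_k=\xi_u(x)\Delta V_k+O(\rho\lambda^{-D_k})+O(\eps_k^{1+\gamma}).
\]
Now \eqref{eq:F} follows from Lemma~\ref{lem:sep}, \eqref{eq:scales} and \eqref{eq:absorb}.

\emph{Step 4: proof of \eqref{eq:P}.} By Lemma~\ref{lem:local}(d), $i_k(x)=i_k(y)$. Let $[p_-,p_+)$ be the half-block of level $k$ containing $0$, and put $d_p=\varphi_k(\sigma^py)-\varphi_k(\sigma^px)$. By Proposition~\ref{prop:balance}, the sum of $d_p$ over any half-block is $O(\eps_k^2)$. Hence
\begin{equation}\label{eq:two}
\Delta P_k=\sum_{p_-\le p<0}d_p+O(\eps_k^2)=-\sum_{0\le p<p_+}d_p+O(\eps_k^2).
\end{equation}
If $b_k(x)=b_k(y)$, then by \eqref{eq:type} these $d_p$, as well as $\Delta s$ and $\Delta v$, are $O(\eps_k^{3L})$, and \eqref{eq:P} holds.

Otherwise, consider the positions in $[p_-,p_+)$ at which $(\omega_0,\dots,\omega_{k-1})$ differs for $x$ and $y$. By Lemma~\ref{lem:interval} they form an interval, and this interval does not contain $0$.

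Suppose that it lies to the right of $0$. By Lemma~\ref{lem:local}(b) and the minimality of $k$, the sequences $x,y$ agree on $[p_--N_{k-1},4D_{k-1}]$. So for $p_-\le p\le0$ the points $\iota_k\sigma^px$ and $\iota_k\sigma^py$ have the same third coordinate. Their first coordinates differ by $O(\eps_k^{3L})$, and their second coordinates differ by $\kappa^{|p|}\Delta v$. In particular $\Delta s=O(\eps_k^{3L})$, and Taylor's formula gives
\[
\sum_{p_-\le p<0}d_p=\sum_{j=1}^{|p_-|}\kappa^j\,\partial_v\varphi(\iota\sigma^{-j}x)\,\Delta v+O(\delta^2+\eps_k\delta+N_k\eps_k^{3L}).
\]
The omitted tail of the series for $\xi_v(x)\Delta v$ is $O(\kappa^{|p_-|}|\Delta v|)$. This is $O(\eps_k^{3L})$, because $x,y$ agree within distance $N_{k-1}$ of $p_-$. So \eqref{eq:P} follows from the first formula in \eqref{eq:two}.

Suppose that the interval lies to the left of $0$. Then $x,y$ agree on $[-4D_{k-1},p_++N_{k-1}]$. For $0\le p<p_+$ the third coordinates are again equal, the second coordinates differ by $O(\eps_k^{3L})$, and the first differ by $\kappa^p\Delta s$. Also $\kappa^{p_+}\Delta s=O(\eps_k^{3L})$ by Lemma~\ref{lem:local}(b). The same computation, applied to the second formula in \eqref{eq:two}, gives \eqref{eq:P}.
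\end{proof}

\subsection{Interpolation}\label{ss:interp}
It remains to prove Proposition~\ref{prop:balance}. We choose $e_k$ by induction on $k$, so suppose that $u_{<k}$ is already defined. For each type $\tau$ of level $k$, fix a point $x_\tau\in S$ of that type and put $z_\tau=\iota_k(x_\tau)$. The next lemma expresses higher $u$-derivatives at one of these points through first derivatives at the others, with moderate coefficients and a very small error.

\begin{lem}\label{lem:interp}
There is an integer $r\ge3L$, independent of $k$, with the following property. Let $k\ge k_0+h$, let $\tau$ be a type of level $k$, and let $2\le l<3L$. Then there are numbers $\mu_{\tau,l}(\tau')$, indexed by the types of level $k$, such that $\sum_{\tau'}|\mu_{\tau,l}(\tau')|=O(\eps_k^{-l/20})$ and
\[
\partial_u^l\varphi(z_\tau)=\sum_{\tau'}\mu_{\tau,l}(\tau')\,\partial_u\varphi(z_{\tau'})+O(\eps_k^{3L-l/20})
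\]
whenever $\|\varphi\|_r\le1$. The implied constants do not depend on the choice of $e_{k_0},\dots,e_{k-1}$.
\end{lem}

\begin{proof}
Write $z_\tau=(s_0,v_0,t_0)$. We work in the half-block of level $k$ of $x_\tau$ that contains $0$. By \eqref{eq:type}, the value of $u_{<k}$ at a position is the third coordinate of $z_{\tau'}$, where $\tau'$ is the type of that position.

Consider two positions with the same type of level $n$, where $k-h\le n<k$. Their values of $u_{<k}$ differ by at most $\eps_n$. If the positions are not congruent modulo $N_{n'+1}$, where $n\le n'<k$, then
\begin{equation}\label{eq:lower}
\text{their values of $u_{<k}$ differ by at least $\eps_{n'}^2$.}
\end{equation}
Indeed, by Lemma~\ref{lem:local}(a) they have the same states below level $n$ and the same symbols within distance $N_{n-1}\ge3D_k$. By Lemma~\ref{lem:local}(d) they have different $\omega_{n'}$. So we can apply Lemma~\ref{lem:sep} at the first level where their states differ.

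\emph{Choice of nodes.} For $3\le j\le h$, put $n=k-j$ and $\nu_j=\lfloor L^{j-1}/(40j)\rfloor$, so that $\nu_j\ge L^{j-1}/(80j)$. In each of the first $\nu_j$ blocks of level $n+1$ in our half-block, choose a position of type $\tau_n(x_\tau)$ that is not congruent to $0$ modulo $N_{n+1}$. This is possible by Lemma~\ref{lem:local}(e). Let $Z_j$ be the set of values of $u_{<k}$ at these positions, and let $Z=\bigcup_jZ_j$. For $t\in Z_j$ we have
\begin{equation}\label{eq:dist}
\eps_{k-j}^2\le|t-t_0|\le\eps_{k-j}.
\end{equation}
By \eqref{eq:lower} and \eqref{eq:dist} the chosen values are distinct, so $\#Z=\sum_j\nu_j$ does not depend on $k$. By \eqref{eq:dist} and the choice of $h$,
\begin{equation}\label{eq:prod}
\prod_{t\in Z}|t-t_0|\le\eps_k^{\sum_j\nu_jL^{-j}}\le\eps_k^{3L},\qquad \min_{t\in Z}|t-t_0|\ge\eps_{k-3}^2\ge\eps_k^{1/20}.
\end{equation}

Fix $t\in Z_j$. The positions chosen for $Z_j$ lie in an interval of length $\nu_jN_{n+1}$ and are all congruent modulo $N_n$. For each of the $j$ values $n'\in[n,k)$, at most $\nu_jN_{n+1}/N_{n'}$ of the other positions are congruent to that of $t$ modulo $N_{n'}$. Since $\eps_{n'}=\eps_k^{N_{n'}/N_k}$, we get from \eqref{eq:lower} that
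\[
\prod_{t'\in Z_j\setminus\{t\}}|t-t'|\ge\eps_k^{2j\nu_jN_{n+1}/N_k}\ge\eps_k^{1/20}.
\]
If $t'\in Z\setminus Z_j$, then by \eqref{eq:dist} one of $|t-t_0|$ and $|t'-t_0|$ is at most half the other, so $|t-t'|\ge|t'-t_0|/2$. Altogether,
\begin{equation}\label{eq:ratio}
\prod_{t'\in Z\setminus\{t\}}\frac{|t_0-t'|}{|t-t'|}=O(\eps_k^{-1/20}).
\end{equation}

\emph{The interpolation formula.} Let $\Lambda_t$, $t\in Z\cup\{t_0\}$, be the Lagrange polynomials for these nodes, and let $\Omega(\zeta)=(\zeta-t_0)\prod_{t\in Z}(\zeta-t)$. On the complex disc $|\zeta-t_0|\le\eps_k^{1/20}$ we have $|\zeta-t|\le2|t_0-t|$ for all $t\in Z$. So on this disc $\Lambda_t=O(\eps_k^{-1/20})$ and $\Omega=O(\eps_k^{3L})$, by \eqref{eq:prod} and \eqref{eq:ratio}. Cauchy's estimates give
\[
\Lambda_t^{(l-1)}(t_0)=O(\eps_k^{-l/20}),\qquad \Omega^{(i)}(t_0)=O(\eps_k^{3L-l/20})\quad(0\le i<l).
\]

Take $r=\#Z+3L+1$, and let $\chi(t)=\partial_u\varphi(s_0,v_0,t)$. Then $\chi-\sum_t\chi(t)\Lambda_t$ is the product of $\Omega$ with a divided difference of $\chi$ of order $\#Z+1$. The derivatives of this divided difference of order less than $l$ are $O(1)$. Differentiating $l-1$ times at $t_0$, we obtain
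\[
\partial_u^l\varphi(z_\tau)=\sum_{t\in Z\cup\{t_0\}}\Lambda_t^{(l-1)}(t_0)\,\chi(t)+O(\eps_k^{3L-l/20}).
\]
Finally, let $\tau'$ be the type of level $k$ of the position chosen for a node $t$. Then $x_{\tau'}$ and $x_\tau$ have the same type of level $k-h$, so they agree within distance $N_{k-h-1}$ of $0$. By \eqref{eq:scales}, $\chi(t)=\partial_u\varphi(z_{\tau'})+O(\eps_k^{3L})$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balance}]
The assertion is trivial for any finite set of levels, so we put $e_k=0$ for the first few values of $k$. For large $k$ we choose $e_k$ so that the assertion holds at level $k+1$. The two halves are treated separately. Fix one of them, with its free pair at $c,c+1$.

A half-block of this kind consists of the blocks of level $k$ numbered by $n\in I=[c-2R,c+2R+1]$. Write $a_n$ for the bits of level $k$, in the same numbering. Among those with $n\in I+[0,R]$, only $a_c=b$ and $a_{c+1}=1-b$ depend on the bit $b$ of the half-block. A type $\tau=(i,b')$ of level $k$ occurs in the block $n$ if and only if $a_{n+j_\tau}=b'$. Here $j_\tau=R$ if $i<N_k/2$, and $j_\tau=0$ otherwise.

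\emph{The unknowns.} The word around the free pair reads $0011\,b\,(1-b)\,1100$. So for each $\tau$ we can select one position of type $\tau$ in one of the blocks $c-1$, $c-3$, $c+2-R$, $c+4-R$. The wire numbered $c$ covers these blocks. On them, $\omega_k$ therefore determines $b$, and it determines the offset $i_{k+1}$ by Lemma~\ref{lem:local}(d). Given numbers $y_\tau$ with $|y_\tau|\le\eps_k^{3/2}$, let $e_k=y_\tau$ at the position selected for $\tau$ when $b=1$. Let $e_k=0$ at all other positions of the half-block, and throughout the half-block when $b=0$. When this is done for both halves, $e_k$ is admissible.

\emph{Expansion.} By \eqref{eq:type}, the value of $u_k$ at a position of the half-block depends only on that position and on $b$. If the position has type $\tau$, then $\iota_{k+1}=z_\tau+(0,0,u_k)+O(\eps_k^{3L})$ there. By Taylor's formula, the sum of $\varphi\circ\iota_{k+1}$ over the half-block is $\Sigma_b+O(N_k\eps_k^{3L})$, where
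\[
\Sigma_b=\sum_\tau\sum_{l=0}^{3L-1}\frac{M_{\tau,l}^b}{l!}\,\partial_u^l\varphi(z_\tau)
\]
and $M^b_{\tau,l}$ is the sum of $u_k^l$ over the positions of type $\tau$. There are at most $L$ such positions. Put $m_{\tau,l}=(M^1_{\tau,l}-M^0_{\tau,l})/l!$. This is a continuous function of $y=(y_\tau)$, and it is $O(\eps_k^l)$. We claim that
\begin{equation}\label{eq:moments}
m_{\tau,0}=0,\qquad m_{\tau,1}=y_\tau .
\end{equation}

At a position of type $\tau$ in the block $n$, we have $V_k-H_k=\sum_{j=0}^R\eta_j(\tau)a_{n+j}$ with coefficients depending only on $\tau$. Indeed, the wires involved and their weights depend only on the offset, and the indices in the sum defining $H_k$ are determined by $\tau$. The indicator of $a_{n+j_\tau}=b'$ is an affine function of $a_{n+j_\tau}$. So it suffices to check that, for $0\le j\le R$, the sums
\[
\sum_{n\in I}a_{n+j}\qquad\text{and}\qquad\sum_{n\in I}a_{n+j_\tau}a_{n+j}
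\]
do not depend on $b$. The first contains both $a_c$ and $a_{c+1}$. The second contains every product of two letters at distance $|j-j_\tau|\le R$ that involves the free pair. Hence it differs from the autocorrelation of the word $(a_n)_{n\in I}$ at this distance by a quantity independent of $b$. Changing $b$ reverses the word, which preserves its autocorrelations. This proves \eqref{eq:moments}.

\emph{A fixed point.} Define a continuous map $\Phi$ on the cube $\{y:|y_\tau|\le\eps_k^{3/2}\text{ for all }\tau\}$ by
\[
\Phi(y)_{\tau'}=-\sum_\tau\sum_{l=2}^{3L-1}m_{\tau,l}(y)\,\mu_{\tau,l}(\tau').
\]
There are $2N_k$ types, so Lemma~\ref{lem:interp} gives $\Phi(y)=O(N_k\eps_k^{19/10})$. Thus for large $k$ the map $\Phi$ sends the cube into itself. By Brouwer's theorem it has a fixed point $y$, which we use to define $e_k$. This choice does not depend on $\varphi$. By \eqref{eq:moments} and Lemma~\ref{lem:interp},
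\[
\Sigma_1-\Sigma_0=\sum_\tau\sum_{l=2}^{3L-1}m_{\tau,l}\Big(\partial_u^l\varphi(z_\tau)-\sum_{\tau'}\mu_{\tau,l}(\tau')\,\partial_u\varphi(z_{\tau'})\Big)=O(N_k\eps_k^{3L}).
\]
Since $N_k\eps_k^{3L}=O(\eps_{k+1}^2)$, the proposition follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Take $m,r,\alpha,S,u$ from Theorem~\ref{thm:cob}, and let $\alpha_0=\alpha/2$. We use two classical facts about a compact set $K\subset\R^n$; see \cite[Chapter~VI, \S2]{Ste70}.
\begin{itemize}
\item \emph{Whitney's extension theorem.} Let $w:K\to\R$ and $\xi:K\to\R^n$ be bounded by $M$. Suppose that for all $z,z'\in K$ we have $|\xi(z')-\xi(z)|\le M|z'-z|^\alpha$ and $|w(z')-w(z)-\xi(z)\cdot(z'-z)|\le M|z'-z|^{1+\alpha}$. Then there is a function $W$ on $\R^n$, of $C^{1+\alpha}$ norm $O(M)$, with $W=w$ and $DW=\xi$ on $K$.
\item \emph{Regularized distance.} There is a function $\varrho$, smooth off $K$ and comparable to $\operatorname{dist}(\cdot,K)$, whose derivatives of order $j$ are $O(\varrho^{1-j})$. In particular $\varrho^{1+\alpha_0}$ is locally of class $C^{1+\alpha_0}$, and it vanishes on $K$ together with its derivative.
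\end{itemize}

\subsection{The diffeomorphism}
Use coordinates $(s,v,u,u')$ on $\R^4$, and let $K=\iota(S)\times\{0\}$. We regard functions on $S$ as functions on $K$. By Theorem~\ref{thm:cob}(i), the function $g$ has a $C^{1+\alpha}$ extension $G_0$ with $DG_0=0$ on $K$. Put
\[
G_1=G_0+\varrho^{1+\alpha_0}.
\]
The projection of $K$ to the $(s,v)$-plane is injective. Its image lies in the union $Q$ of the two open squares of side $1/100$ centered at $(0,0)$ and $(0,1)$.

\begin{lem}\label{lem:cut}
For every $\eta>0$ there is a function $G\in C^{1+\alpha_0}(\R^4)$, with compact support in $Q\times\R^2$, which equals $G_1$ near $K$ and satisfies $|\partial_uG|,|\partial_{u'}G|\le\eta$.
\end{lem}

\begin{proof}
Choose $d>0$ such that the partial derivatives of $G_1$ are at most $\eta/2$ within distance $2d$ of $K$. Choose a smooth function $U(s,v)$ with $|U-u|\le d/4$ on $K$. Choose a smooth $\chi:\R\to[-d,d]$ with $|\chi'|\le1$ and $\chi(t)=t$ for $|t|\le d/2$. Let $\zeta(s,v)\in[0,1]$ be a smooth cutoff equal to $1$ near the projection of $K$, with support in $Q$ so small that $(s,v,U(s,v),0)$ is within distance $d$ of $K$ on it. The function
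\[
\zeta(s,v)\,G_1\big(s,v,U+\chi(u-U),\chi(u')\big)
\]
is bounded and equals $G_1$ near $K$, and its derivatives in $u$ and $u'$ are at most $\eta/2$. Multiply it by a cutoff in $(u,u')$ that equals $1$ near $K$ and varies slowly enough.
\end{proof}

Write $(1,0)=e^+-e^-$, where $Ae^\pm=\lambda^{\pm1}e^\pm$. Then $e^+\approx(0.72,0.45)$. For $\vartheta>0$ define $\Pi:\R^4\to\T^2\times\T^2$ by
\[
\Pi(s,v,u,u')=\big(se^-+ve^+,\ \vartheta(ue^++u'e^-)\big).
\]
Let $B\subset\R^2$ be an open square such that $Q\times B$ contains $K$ and the support of $G$. For small $\vartheta$ the map $\Pi$ is injective on $Q\times B$, and we use it as a chart there. Extend $G\circ\Pi^{-1}$ by zero outside the chart, and define
\[
T(z)=(A^m\times A)z+\big(0,\ \vartheta\,G(\Pi^{-1}z)\,e^+\big).
\]
The added term is $O(\vartheta)$, and so are its derivatives along the first factor. Its derivatives along the second factor are $O(\eta)$. Choosing first $\eta$ and then $\vartheta$ small, we make $T$ as $C^1$-close to $A^m\times A$ as we wish. So $T$ is an Anosov diffeomorphism of class $C^{1+\alpha_0}$.

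Since $\kappa^{-1}e^+-\kappa e^-=A^m(1,0)\in\Z^2$, near $K$ the map $T$ reads in the chart as
\begin{equation}\label{eq:chart}
(s,v,u,u')\mapsto\big(\kappa(s+j),\ \kappa^{-1}(v-j),\ \lambda u+G_1,\ \lambda^{-1}u'\big).
\end{equation}
Here $j\in\{0,1\}$ labels the square of $Q$ centered at $(0,j)$. Hence $T$ maps $(\iota(x),0)$ to $(\iota(\sigma x),0)$. We identify $K$ with $\Pi(K)$, so that $T|_K$ is conjugate to $\sigma|_S$.

By Theorem~\ref{thm:cob}(ii), every smooth function on $\T^4$ has the same integral with respect to all invariant measures on $K$. So $K$ carries exactly one invariant probability measure $\mu$. It is non-atomic, because $K$ contains no periodic point.

\subsection{The open set of functions}
Let $f_0\in C^\infty(\T^4)$ be equal to the coordinate $u$ near $K$. Let $\mathcal U$ be a $C^r$ ball about $f_0$, so small that $\partial_u\varphi\ge1/2$ on $K$ for all $\varphi\in\mathcal U$. All constants below are uniform over $\varphi\in\mathcal U$.

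Apply Theorem~\ref{thm:cob}(ii) to a fixed multiple of $(s,v,u)\mapsto\varphi(\Pi(s,v,u,0))$, and rescale. This gives $\bar\varphi$, $w$ and $\xi$. Add to $\xi$ the fourth component
\[
\xi_{u'}(x)=-\sum_{j\ge0}\lambda^{-j}\,\partial_{u'}\varphi(\iota(\sigma^jx),0).
\]
By Theorem~\ref{thm:cob}(iii), all four components are $\alpha$-H\"older on $K$. The estimate \eqref{eq:whit} is unaffected, since $u'=0$ on $K$. So Whitney's theorem gives a function $W$ of bounded $C^{1+\alpha}$ norm with $W=w$ and $DW=\xi$ on $K$. After multiplying by a fixed cutoff, we regard $W$ as a function on $\T^4$. The formulas for $\xi$ give
\begin{equation}\label{eq:xi}
\xi(\sigma x)\cdot\operatorname{diag}(\kappa,\kappa^{-1},\lambda,\lambda^{-1})-\xi(x)=D\varphi(\iota(x),0),\qquad
\xi_u\ge\frac1{2(\lambda-1)}>\frac14 .
\end{equation}

Let $T_0$ be the map \eqref{eq:chart} with $G_0$ in place of $G_1$, defined near $K$. It is of class $C^{1+\alpha}$. It agrees with $T$ on $K$, where its derivative is the diagonal matrix in \eqref{eq:xi}. So the function $W\circ T_0-W-\varphi+\bar\varphi$ has bounded $C^{1+\alpha}$ norm near $K$, and it vanishes on $K$ together with its derivative. It is therefore $O(\varrho^{1+\alpha})$.

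On the other hand, $T=T_0+(0,0,\varrho^{1+\alpha_0},0)$ near $K$. By the mean value theorem and \eqref{eq:xi},
\[
W\circ T-W\circ T_0\ge\big(\tfrac14-O(\varrho^\alpha)\big)\varrho^{1+\alpha_0}.
\]
Since $\alpha_0<\alpha$, there is an open neighborhood $\mathcal V$ of $K$, independent of $\varphi$, on which
\[
E_\varphi:=W\circ T-W-\varphi+\bar\varphi\ \ge\ \tfrac18\varrho^{1+\alpha_0}.
\]
Moreover $E_\varphi=0$ on $K$, and there is a constant $C'$ with $E_\varphi\ge-C'$ on all of $\T^4$.

\begin{proof}[Completion of the proof of the Main Theorem]
Choose $f_1\in C^\infty(\T^4)$ with $f_1\ge0$, $f_1=0$ on $K$, and $f_1>C'$ outside $\mathcal V$. Put $f=f_0-f_1$. The functions $\varphi-f_1$, $\varphi\in\mathcal U$, form a $C^r$ neighborhood of $f$. For each of them and each $\nu\in\mathcal M(T)$,
\[
\int(\varphi-f_1)\dif\nu=\bar\varphi-\int(E_\varphi+f_1)\dif\nu .
\]
The continuous function $E_\varphi+f_1$ vanishes on $K$ and is positive elsewhere. So the left side is at most $\bar\varphi$, with equality exactly when $\nu(K)=1$, that is, when $\nu=\mu$.
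\end{proof}

\section{Proof of Corollary~\ref{cor:prev}}\label{sec:cor}

Let $\mathcal O\subset C^r(\T^4)$ be an open neighborhood of $f$ as in the Main Theorem. No member of $\mathcal O$ has a periodic maximizing measure.

For $n\ge r$, including $n=\infty$, the set $\mathcal O\cap C^n(\T^4)$ is open in $C^n(\T^4)$ and contains $f$. So its complement is not dense. Prevalent sets are dense \cite{HSY92}, and (1) follows.

Trigonometric polynomials are dense in $C^r(\T^4)$, so $\mathcal O$ contains one of them. For every $n$ at least its degree, $\mathcal O$ meets the space of trigonometric polynomials of degree at most $n$ in a non-empty open set. This proves (2). \qed

\end{document}
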